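\documentclass[a4paper,UKenglish]{lipics-v2021}
\hideLIPIcs
\nolinenumbers

\title{Promise Model Checking from the Other Side: Total FPT-Inapproximability of Clique under ETH}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\titlerunning{Total FPT-Inapproximability of Clique under ETH}
\authorrunning{Claude}
\Copyright{Claude}
\ccsdesc{Theory of computation~Problems, reductions and completeness}
\keywords{Promise problems, parameterized approximation, clique, Exponential Time Hypothesis}

\newcommand{\rel}[1]{\mathbb{#1}}
\newcommand{\tuple}[1]{\mathbf{#1}}
\newcommand{\AB}{(\rel A,\rel B)}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PHom}{\mathrm{PHom}}
\newcommand{\yes}{\mathtt{Yes}}
\newcommand{\no}{\mathtt{No}}
\newcommand{\FPT}{\mathrm{FPT}}
\newcommand{\Wone}{\mathrm{W[1]}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\paragr}[1]{\smallskip\noindent\textbf{#1}}

\begin{document}

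\maketitle

\begin{abstract}
The clique problem is the model checking problem for sentences asserting that some $k$ vertices are pairwise adjacent. In its promise version, a strong sentence asks for $k$ such vertices, a weak one asks for $l \leq k$ of them, and we have to tell graphs that satisfy the former from graphs that violate the latter.

We prove that, under the Exponential Time Hypothesis (ETH), this requires time $N^{\Omega(l)}$ on $N$-vertex graphs, no matter how large $k$ is. Hence no fixed-parameter algorithm approximates the clique number with any nontrivial guarantee. This conclusion was previously derived from the stronger Gap-ETH. The result follows from a hardness criterion for promise homomorphism problems that is stated in terms of multi-homomorphisms. Our construction also gives the optimal lower bound $N^{\Omega(k)}$, under ETH, for approximating binary CSPs with $k$ variables and domain size $N$ within any constant factor.
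\end{abstract}

\section{Introduction}

Finding a clique of size $k$ is the basic intractable problem of parameterized complexity. It is $\Wone$-complete~\cite{DF95}, and the exponent of the obvious $N^{O(k)}$ algorithm is optimal up to a constant factor unless the Exponential Time Hypothesis (ETH) fails~\cite{CHKX06}. We view it as a model checking problem: a graph $\rel X$ has a $k$-clique exactly when it satisfies the $\{\exists,\land\}$-sentence $\exists x_1 \dots \exists x_k \bigwedge_{i<j} E(x_i,x_j)$, that is, when the complete graph $\rel K_k$ has a homomorphism to $\rel X$.

This paper asks whether the problem becomes easier when a much smaller clique is an acceptable answer. Subsection~\ref{subsec:mc} places the question among promise model checking problems, Subsection~\ref{subsec:clique} reviews what is known about it, and Subsection~\ref{subsec:contrib} presents our results.

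\subsection{Promise model checking from the other side} \label{subsec:mc}

Model checking can be restricted through the model or through the sentence. Asimi, Barto, and Butti~\cite{ABB22} fix a strong and a weak \emph{model} and let the sentence vary. Their reductions rest on \emph{promise definability}. A gadget is read in two ways, and it is correct if its strong reading accepts every intended tuple and its weak reading accepts only permitted ones. For equality-free existential positive logic, they show that such definitions are governed by multi-valued homomorphisms.

On the other side, one fixes a strong and a weak \emph{sentence} and lets the model vary. For $\{\exists,\land\}$-sentences, this gives the left-hand side restricted promise CSP of Asimi, Barto, and Dalmau~\cite{ABD24}. The two sentences are represented by structures $\rel A \to \rel B$, and the problem $\PHom\AB$ is to distinguish $\rel B \to \rel X$ from $\rel A \not\to \rel X$. Without a promise, Grohe's theorem~\cite{Gro07} describes the tractable classes of bounded arity. With a promise, even pairs of complete graphs pose a well-known open problem.

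\subsection{Promise clique problem} \label{subsec:clique}

The problem $\PHom(\rel K_l,\rel K_k)$ is to distinguish graphs with a $k$-clique from graphs with no $l$-clique. The clique problem is called \emph{totally FPT-inapproximable} if there is no unbounded function $l=l(k)$ for which this can be done in time $F(k) N^{O(1)}$. Whether this is so is one of the original questions of parameterized approximation, see the surveys~\cite{Marx08,FKLM20}.

Chalermsook et al.~\cite{CCK20} proved total FPT-inapproximability, with the tight bound $N^{\Omega(l)}$, under Gap-ETH. That hypothesis postulates the exponential hardness of \emph{approximating} 3-SAT, so it supplies a gap from the start. Much subsequent work has aimed at creating the gap instead. Lin~\cite{Lin21} ruled out constant ratios under $\FPT \neq \Wone$, and Karthik and Khot~\cite{KK22} extended this to ratios $k^{o(1)}$, see also~\cite{CFLL25}. Under ETH, Lin, Ren, Sun, and Wang~\cite{LRSW23} reached $l = k^{o(1)}$.

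A closely related line of work concerns binary CSPs with $k$ variables over a domain of size $N$. The Parameterized Inapproximability Hypothesis~\cite{LRSZ20} says that they admit no fixed-parameter approximation scheme. Guruswami, Lin, Ren, Sun, and Wu derived it from ETH~\cite{GLRSW24} and then obtained the lower bound $N^{k^{1-o(1)}}$~\cite{GLRSW25}. Bafna, Karthik, and Minzer~\cite{BKM25} improved the bound to $N^{k/\mathrm{polylog}\,k}$, also for constant-factor approximation of cliques. Figure~\ref{fig:known} collects the results for cliques. In every result under ETH or $\FPT \neq \Wone$ that we know of, $l$ has to grow with $k$ at some prescribed rate.

\begin{figure}[h]
\begin{center}
\begin{tabular}{|c|c|c|}
\hline
Weak size $l$ & Hypothesis & Lower bound \\
\hline\hline
$k$ & ETH & $N^{\Omega(k)}$ \cite{CHKX06} \\ \hline
$\varepsilon k$ & ETH & $N^{k/\mathrm{polylog}\,k}$ \cite{BKM25} \\ \hline
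$k^{1-o(1)}$ & $\FPT \neq \Wone$ & not in $\FPT$ \cite{KK22,CFLL25} \\ \hline
a function in $k^{o(1)}$ & ETH & not in $\FPT$ \cite{LRSW23} \\ \hline
any unbounded function & Gap-ETH & $N^{\Omega(l)}$ \cite{CCK20} \\ \hline
\end{tabular}
\caption{\label{fig:known} Earlier lower bounds for $\PHom(\rel K_l,\rel K_k)$.}
\end{center}
\end{figure}

\begin{example} \label{ex:poly}
Choose distinct elements $\alpha_1, \dots, \alpha_k$ of a finite field. Consider the graph whose vertices are triples $(u,r,c)$, where $u \in [k]$ and $r,c$ are polynomials of degree less than $l$ with $r(\alpha_u)=c(\alpha_u)$. Vertices $(u,r,c)$ and $(v,r',c')$ with $u \neq v$ are adjacent if $r(\alpha_v)=c'(\alpha_u)$ and $r'(\alpha_u)=c(\alpha_v)$.

Every bivariate polynomial $P$ of degree less than $l$ in each variable gives a $k$-clique, namely the triples $(u,P(\alpha_u,\cdot),P(\cdot,\alpha_u))$. Conversely, every $l$-clique comes from such a $P$. A vertex stores $2l$ field elements whereas $P$ has $l^2$ coefficients, so one may hope to encode $n$ Boolean variables in a graph with $2^{O(n/l)}$ vertices. However, the field needs at least $k$ elements. If each coefficient carries one Boolean variable, the exponent grows by a factor $\log k$, and nothing is gained when $k$ is huge compared to $l$.
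\end{example}

\subsection{Contributions} \label{subsec:contrib}

We settle the question under ETH. Corollary~\ref{cor:clique} gives an absolute constant $c>0$ such that $\PHom(\rel K_l,\rel K_k)$ cannot be solved in time $O(N^{cl})$, for all sufficiently large $l$ and \emph{all} $k \geq l$. Total FPT-inapproximability follows in Corollary~\ref{cor:total}. Both are consequences of Theorem~\ref{thm:criterion}, which applies to arbitrary pairs of structures and bounds the exponent from below by a parameter that we call the \emph{spread}.

For binary CSPs, Theorem~\ref{thm:csp} shows that distinguishing satisfiable instances from those of value less than $\varepsilon$ requires time $N^{\Omega(\varepsilon^2 k)}$. This removes the polylogarithmic loss from the exponent in~\cite{BKM25}. Our instances have a constraint on every pair of variables, while theirs have only $O(k)$ constraints, and we claim no improvement for such sparse instances. The results are listed in Figure~\ref{fig:results}. We do not prove them under the weaker assumption $\FPT \neq \Wone$.

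\begin{figure}[h]
\begin{center}
\begin{tabular}{|c|c|c|}
\hline
Problem & Condition & Lower bound \\
\hline\hline
$\PHom(\rel K_l,\rel K_k)$ & any $k \geq l$ & $N^{\Omega(l)}$ \\ \hline
$\PHom\AB$ & arity $r$, spread at least $l$ & $\|\rel X\|^{\Omega(l/r)}$ \\ \hline
binary CSP, value $1$ or less than $\varepsilon$ & $k$ variables & $N^{\Omega(\varepsilon^2 k)}$ \\ \hline
\end{tabular}
\caption{\label{fig:results} Our lower bounds under ETH. All hidden constants are absolute.}
\end{center}
\end{figure}

The proof is phrased in terms of an analogue of promise definability from~\cite{ABB22}, although it uses no theorem of that paper. Our gadget is a list of $k$ pairs of local tests. Its strong reading requires all the tests to pass, and its weak reading requires only $l$ tests of each kind. We show that the satisfying assignments of a formula can be promise-defined by tests that read $O(n/l)$ bits each. To this end, we arrange the formula on a grid and replace the polynomials of Example~\ref{ex:poly} by functions on a curve with many rational points. Each Boolean value is stored at a rational point. Each test reads a Taylor expansion at another point, to an order so high that any $l$ expansions determine the function.

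The algebraic tools come from earlier work. Checking constraints through rows and columns of a bivariate polynomial goes back to Polishchuk and Spielman~\cite{PS94}, and certifying that a polynomial vanishes on a set by an auxiliary codeword is standard, see~\cite{BS08}. Meir~\cite{Meir13} replaced polynomials by tensor products of multiplicative codes. Curves were used to multiply with constant overhead in~\cite{CC88}, to obtain constant-rate PCPs in~\cite{BKKMS16}, and to save logarithmic factors in hardness of approximation in~\cite{Rub18,KLM19}. Codes given by Taylor expansions appear in~\cite{RT97}. The graph of consistent views is in the style of~\cite{FGLSS96}, and Lemmata~\ref{lem:third} and~\ref{lem:closed} follow the transitivity argument of Raz and Safra~\cite{RS97}. What we add is a combination of these tools in which the cost does not depend on $k$.

\section{Preliminaries}

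\paragr{Structures.}
We write $[k]=\{1,\dots,k\}$. All structures are finite and relational, and the universe of $\rel A$ is denoted $A$. The \emph{arity} of a structure is the largest arity of its relations, and $\|\rel A\|$ is the size of its universe plus the total length of its tuples. We write $\rel A \to \rel B$ if there is a homomorphism from $\rel A$ to $\rel B$. A \emph{graph} has one symmetric loopless binary relation, and $\omega(\rel X)$ is the size of a largest clique in a graph $\rel X$.

For structures $\rel A \to \rel B$, the problem $\PHom\AB$ is as follows.

\smallskip
Input: a structure $\rel X$ in the signature of $\rel A$ and $\rel B$;

Output: $\yes$ if $\rel B \to \rel X$; $\no$ if $\rel A \not\to \rel X$.
\smallskip

\noindent
Any output is allowed on the remaining inputs. For a class $\Gamma$ of such pairs, $\PHom(\Gamma)$ receives $\AB \in \Gamma$ together with $\rel X$. It is \emph{fixed-parameter tractable} if it can be solved in time $F(\|\rel A\|+\|\rel B\|)\,\|\rel X\|^{O(1)}$ for some computable $F$. Our lower bounds hold for individual pairs, so computability plays no role in them.

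\paragr{Multi-homomorphisms.}
Following~\cite{ABB22}, a \emph{multi-homomorphism} from $\rel A$ to $\rel B$ assigns a nonempty set $\mu(a) \subseteq B$ to each $a \in A$ so that $\mu(a_1) \times \dots \times \mu(a_r) \subseteq R^{\rel B}$ whenever $(a_1,\dots,a_r) \in R^{\rel A}$.

Let $\rel E$ be the structure on $\{1,2\}$ with the single binary relation $\{(1,2)\}$. Let $\rel A^\circ$ be the structure on $A$ whose binary relation holds between two elements if they are equal or occur together in a tuple of $\rel A$. A multi-homomorphism from $\rel E$ to $\rel A^\circ$ is thus a pair of nonempty, possibly overlapping sets that are completely joined in $\rel A^\circ$.

\paragr{Exponential Time Hypothesis.}
Call a CNF formula \emph{sparse} if each clause has between one and three literals and each variable has at most three occurrences. ETH~\cite{IP01} states that 3-SAT with $n$ variables is not solvable in time $O(2^{\delta n})$ for some $\delta>0$. By the sparsification lemma~\cite{IPZ01} and the usual splitting of variables~\cite{Tov84}, it is equivalent to the following statement, whose constant $\delta$ we fix whenever ETH is assumed.

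\begin{quote}
There is $\delta>0$ such that satisfiability of sparse formulas with $n$ variables cannot be decided in time $O(2^{\delta n})$.
\end{quote}

\paragr{Linear algebra and function fields.}
Vector spaces, algebras, and tensor products are taken over the field $\F$ with nine elements. We use that linear maps acting on different tensor factors commute, and that an injective linear map stays injective when tensored with an identity.

Our reference for function fields is~\cite{Sti09}. For a divisor $G$ of a function field of genus $\gamma$, the Riemann--Roch space $\mathcal L(G)$ has dimension $\deg G+1-\gamma$ provided that $\deg G \geq 2\gamma-1$. If $P$ is a rational place, then a nonzero element of $\mathcal L(aP)$ has at most $a$ zeros, counted with multiplicity. Apart from these textbook facts, we need one theorem.

\begin{theorem}[\cite{GS95}] \label{thm:curves}
There is a sequence of function fields with full constant field $\F$ whose genera tend to infinity and for which the number of rational places divided by the genus tends to $2$.
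\end{theorem}

\section{Promise definability} \label{sec:def}

Throughout this section and the next one, integers $k \geq l \geq 1$ are fixed. We construct a code, use it to define small views of a large tensor, and then introduce promise definitions built from tests on these views.

\subsection{A multiplicative code}

In the following lemma, the maps $\pi_i$ read the stored data and the maps $\rho_u$ produce the views. The important feature is that the constants $12$ and $13$ do not depend on $k$.

\begin{lemma} \label{lem:code}
There exist positive integers $D$ and $b \leq 13D/l$, a commutative $\F$-algebra $\mathcal O$, subspaces $V \subseteq W \subseteq \mathcal O$, and algebra homomorphisms
\[
\pi_1,\dots,\pi_D \colon \mathcal O \to \F, \qquad \rho_1,\dots,\rho_k \colon \mathcal O \to J := \F[t]/(t^b)
\]
with the following properties.
\begin{enumerate}
\item The space $V$ has a basis $e_1,\dots,e_D$ such that $\pi_i(e_i)=1$ and $\pi_i(e_j)=0$ for $i \neq j$.
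\item The space $W$ contains all products of at most four elements of $V$, and $\dim W \leq 12D$.
\item For every $U \subseteq [k]$ with $|U| \geq l$, the map $(\rho_u)_{u \in U} \colon W \to J^U$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:curves}, there is a function field of some genus $D \geq l$ with at least $D+k+1$ rational places. Pick distinct rational places $P_\infty$, $P_1,\dots,P_D$, $Q_1,\dots,Q_k$, and let $\mathcal O$ consist of the functions with no pole outside $P_\infty$. Set $b=\lceil 12D/l \rceil$, which is at most $13D/l$ as $D \geq l$. Let $\pi_i$ be evaluation at $P_i$. Let $\rho_u$ be the expansion in a local parameter $t$ at $Q_u$, truncated modulo $t^b$.

Put $a=3D-1$. The space $\mathcal L(aP_\infty)$ has dimension $2D$. The kernel of $(\pi_1,\dots,\pi_D)$ on this space is $\mathcal L(aP_\infty-P_1-\dots-P_D)$, whose divisor has degree $2D-1$, so the kernel has dimension $D$. Therefore $(\pi_1,\dots,\pi_D)$ maps $\mathcal L(aP_\infty)$ onto $\F^D$. We choose preimages $e_1,\dots,e_D$ of the unit vectors and let $V$ be their span. This gives the first item.

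The second item holds for $W=\mathcal L(4aP_\infty)$. For the third one, suppose that $w \in W$ and $\rho_u(w)=0$ for all $u \in U$. Then $w$ vanishes to order at least $b$ at each of at least $l$ places. Since $lb \geq 12D>4a$, we get $w=0$.
\end{proof}

We fix these objects and write
\[
W_0=\{w \in W : \pi_1(w)=\dots=\pi_D(w)=0\}.
\]
By the first two items, $\dim W_0 \leq 11D$. Our algorithms use only the finite tables describing the $\rho_u$ on bases of $V$ and $W_0$. These tables depend on $k$ and $l$ alone and can be built into the algorithms.

\subsection{Views}

Let $m$ be a positive multiple of $D$. We work in the external direct sum
\begin{equation} \label{eq:T}
T=(V \otimes V \otimes \F^m) \ \oplus\ (W_0 \otimes V \otimes \F^m) \ \oplus\ (V \otimes W_0 \otimes \F^m).
\end{equation}
The first summand will hold an assignment, and the other two will certify that it satisfies the constraints. We fix a linear identification of $\F^m$ with $V \otimes \F^{m/D}$. Each summand then has the form $S_1 \otimes S_2 \otimes S_3 \otimes \F^{m/D}$, where $S_1,S_2,S_3$ are subspaces of $W$. The third factor is needed only for binary CSPs.

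For a \emph{direction} $a \in [3]$, let $T^a$ be obtained from $T$ by replacing $S_a$ with $J$ in every summand. We write $\rho^a_u$ for the map that applies $\rho_u$ to the $a$-th factor of every summand. Thus $\rho_u^a$ maps $T$ to $T^a$, and it also acts on $T^{a'}$ for $a' \neq a$. Counting dimensions gives $\dim T^1, \dim T^2 \leq 13bDm$ and $\dim T^3 \leq 23bDm$, so
\begin{equation} \label{eq:dim}
\dim T^a \leq 299\, D^2m/l \qquad \text{for all } a \in [3].
\end{equation}

A \emph{view at $u$ in direction $a$} is an element of $T^a$ labelled by $u \in [k]$. A view $\tuple p$ at $u$ in direction $a$ and a view $\tuple q$ at $v$ in direction $a' \neq a$ \emph{agree} if
\[
\rho_v^{a'}(\tuple p)=\rho_u^{a}(\tuple q).
\]
Here $u=v$ is allowed. The views $\rho_u^a(\tuple t)$ and $\rho_v^{a'}(\tuple t)$ of one tensor $\tuple t \in T$ always agree. The converse requires only $l$ views in each of two directions.

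\begin{lemma} \label{lem:glue}
Let $U,U' \subseteq [k]$ have size at least $l$. For $u \in U$ let $\tuple r_u$ be a view at $u$ in direction $1$, and for $v \in U'$ let $\tuple c_v$ be a view at $v$ in direction $2$. If every $\tuple r_u$ agrees with every $\tuple c_v$, then there is $\tuple t \in T$ such that $\rho_u^1(\tuple t)=\tuple r_u$ and $\rho_v^2(\tuple t)=\tuple c_v$ for all $u \in U$, $v \in U'$.
\end{lemma}

\begin{proof}
The summands can be handled separately, so consider one of them, $S_1 \otimes S_2 \otimes \F^m$. By Lemma~\ref{lem:code}, the maps $\alpha=(\rho_u)_{u \in U}$ on $S_1$ and $\beta=(\rho_v)_{v \in U'}$ on $S_2$ are injective. Let $\alpha^-$ be a linear left inverse of $\alpha$. We let $\alpha,\alpha^-$ act on the first factor and $\beta$ on the second.

The given views form elements $\tuple r \in J^U \otimes S_2 \otimes \F^m$ and $\tuple c \in S_1 \otimes J^{U'} \otimes \F^m$, and their agreement says that $\beta\tuple r=\alpha\tuple c$. Set $\tuple t=\alpha^-\tuple r$. Then $\beta\tuple t=\alpha^-\beta\tuple r=\alpha^-\alpha\tuple c=\tuple c$. Moreover, $\beta\alpha\tuple t=\alpha\beta\tuple t=\alpha\tuple c=\beta\tuple r$, and the injectivity of $\beta$ yields $\alpha\tuple t=\tuple r$.
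\end{proof}

Agreement of two views can also be inferred from the remaining direction.

\begin{lemma} \label{lem:third}
Let $\{a,a',a''\}=[3]$, let $\tuple p$ be a view at $u$ in direction $a$, and let $\tuple q$ be a view at $v$ in direction $a'$. Suppose that, for at least $l$ values $w \in [k]$, some view $\tuple s_w$ at $w$ in direction $a''$ agrees with both $\tuple p$ and $\tuple q$. Then $\tuple p$ and $\tuple q$ agree.
\end{lemma}

\begin{proof}
For each such $w$ we have
\[
\rho_w^{a''}\bigl(\rho_v^{a'}\tuple p-\rho_u^a\tuple q\bigr)
=\rho_v^{a'}\rho_w^{a''}\tuple p-\rho_u^a\rho_w^{a''}\tuple q
=\rho_v^{a'}\rho_u^a\tuple s_w-\rho_u^a\rho_v^{a'}\tuple s_w=0.
\]
These maps $\rho_w^{a''}$ are jointly injective by Lemma~\ref{lem:code}, so $\rho_v^{a'}\tuple p=\rho_u^a\tuple q$.
\end{proof}

\subsection{Local conditions}

We can now state an analogue of promise definability in our setting.

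\begin{definition}
A \emph{local condition} $M$ consists of sets $M_u^1 \subseteq T^1$ and $M_u^2 \subseteq T^2$ for $u \in [k]$. A tensor $\tuple t \in T$ satisfies $M$
\begin{itemize}
\item \emph{strongly} if $\rho_u^a(\tuple t) \in M_u^a$ for all $a \in [2]$ and $u \in [k]$;
\item \emph{weakly} if, for each $a \in [2]$, we have $\rho_u^a(\tuple t) \in M_u^a$ for at least $l$ values of $u$.
\end{itemize}
We say that $M$ \emph{promise-defines} a set $S \subseteq T$ if every member of $S$ satisfies $M$ strongly and every tensor that satisfies $M$ weakly belongs to $S$.
\end{definition}

A promise definition allows us to recognize whether $S$ is empty by looking at views only.

\begin{theorem} \label{thm:views}
Suppose that $M$ promise-defines $S$.
\begin{enumerate}
\item If $S \neq \emptyset$, then there are views $\tuple r_u \in M_u^1$, $\tuple c_u \in M_u^2$, $\tuple s_u \in T^3$ at each $u \in [k]$ such that any two of these $3k$ views in different directions agree.
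\item Let $U,U' \subseteq [k]$ have size at least $l$. If there are views $\tuple r_u \in M_u^1$ at $u \in U$ and $\tuple c_v \in M_v^2$ at $v \in U'$ such that every $\tuple r_u$ agrees with every $\tuple c_v$, then $S \neq \emptyset$.
\end{enumerate}
\end{theorem}

\begin{proof}
For the first item, take all the views of some $\tuple t \in S$. For the second one, the tensor provided by Lemma~\ref{lem:glue} satisfies $M$ weakly, so it lies in $S$.
\end{proof}

\section{Defining satisfiability} \label{sec:sat}

This section turns a sparse formula into a promise-definable set. We first write the formula as equations on the rows and columns of an array, and then test all the rows, and all the columns, simultaneously.

\subsection{Arrangement on a grid}

For an array $x \in \F^{D \times D \times m}$, its $i$-th \emph{row} $x_{i\bullet}$ and its $j$-th \emph{column} $x_{\bullet j}$ are the elements of $\F^{D \times m}$ obtained by fixing the first and the second index, respectively. Grouping variables and clauses into constantly many classes is a standard first step, see, e.g.,~\cite{GLRSW24}. We need a version that loses only an absolute constant factor.

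\begin{lemma} \label{lem:grid}
Let $\theta$ be a sparse formula with $n$ variables, where $n$ is sufficiently large in terms of $D$. In time polynomial in $n$, one can compute a positive multiple $m$ of $D$ with $D^2m \leq 13n$ and polynomial maps $\Phi_i,\Psi_j \colon \F^{D \times m} \to \F^{D \times m}$ of degree at most three, for $i,j \in [D]$, such that $\theta$ is satisfiable if and only if the system
\begin{equation} \label{eq:grid}
\Phi_i(x_{i\bullet})=0 \quad (i \in [D]), \qquad \Psi_j(x_{\bullet j})=0 \quad (j \in [D])
\end{equation}
has a solution $x \in \F^{D \times D \times m}$.
\end{lemma}

\begin{proof}
Distribute the variables evenly among $D$ rows. The variables of any one row then have at most $s=3\lceil n/D \rceil$ occurrences in total. Next we assign the clauses to $D$ columns, one at a time. An occurrence of a variable from row $i$ in a clause from column $j$ is placed in the cell $(i,j)$.

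Call a cell \emph{full} if it holds at least $\tau=\lceil 4s/D \rceil$ occurrences. Each row has at most $s/\tau \leq D/4$ full cells. A clause involves at most three rows, so there is a column in which none of these rows has a full cell, and we put the clause there. In the end, each cell holds at most $\tau+2$ occurrences. Let $m$ be the least multiple of $D$ with $m \geq \tau+2$. For large $n$,
\[
D^2m \leq 4sD+3D^2+D^3 \leq 12n+12D+3D^2+D^3 \leq 13n.
\]

Give the occurrences in the cell $(i,j)$ distinct positions $p=(i,j,d)$ with $d \in [m]$. For every two consecutive occurrences $p,p'$ of one variable, the polynomial $x_p-x_{p'}$ becomes a coordinate of $\Phi_i$, where $i$ is the row of the variable. For every clause, we multiply the factors $x_p-1$ for its positive occurrences and $x_p$ for its negative occurrences. The product becomes a coordinate of $\Psi_j$, where $j$ is the column of the clause. Each map receives at most $Dm$ coordinates in this way, and we set its other coordinates to zero.

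A satisfying assignment, written with $0$ and $1$, solves (\ref{eq:grid}). Conversely, in a solution of (\ref{eq:grid}) all the occurrences of a variable have the same value, and we declare the variable true exactly if this value is $1$. Every clause has a vanishing factor, and the corresponding literal is true.
\end{proof}

\subsection{A promise definition}

The next proposition is the common source of all our lower bounds.

\begin{proposition} \label{prop:main}
There is an absolute constant $\kappa$ with the following property. For all fixed $k \geq l \geq 1$ and every sparse formula $\theta$ with sufficiently many variables $n$, there are $m$, a set $S \subseteq T$, and a local condition $M$ such that
\begin{enumerate}
\item $S \neq \emptyset$ if and only if $\theta$ is satisfiable;
\item $M$ promise-defines $S$;
\item $|T^a| \leq 2^{\kappa n/l}$ for all $a \in [3]$;
\item given $\theta$, one can compute $m$, decide membership in $M_u^a$, and decide agreement of two views in time polynomial in $n$.
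\end{enumerate}
\end{proposition}

\begin{proof}
Take $m$, $\Phi_i$, and $\Psi_j$ from Lemma~\ref{lem:grid}. By (\ref{eq:dim}), $\dim T^a \leq 3887n/l$, so the third item holds with $\kappa=3887\log_2 9$.

We identify an array $x$ with the tensor $\sum_{i,j} e_i \otimes e_j \otimes x_{ij} \in V \otimes V \otimes \F^m$, where $x_{ij} \in \F^m$. For any vector space $Z$, the basis $e_1,\dots,e_D$ of the \emph{second} factor identifies $Z \otimes V \otimes \F^m$ with $Z^{D \times m}$. In particular, $x$ becomes a $D \times m$ matrix over $V$. Applying $\pi_i$ to its entries gives the row $x_{i\bullet}$, and applying $\rho_u$ to its entries gives $\rho_u^1(x)$.

Now merge the row equations into one polynomial map with coefficients in $V$,
\[
\Phi=\sum_{i \in [D]} e_i\Phi_i.
\]
Every monomial of $\Phi$ is a coefficient from $V$ times at most three variables. By the second item of Lemma~\ref{lem:code}, $\Phi(x)$ lies in $W^{D \times m}=W \otimes V \otimes \F^m$. Let $\Phi^u$ be the polynomial map over $J$ obtained by applying $\rho_u$ to the coefficients of $\Phi$. Since $\pi_i$ and $\rho_u$ are algebra homomorphisms,
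\begin{equation} \label{eq:commute}
\pi_i(\Phi(x))=\Phi_i(x_{i\bullet}), \qquad \rho_u^1(\Phi(x))=\Phi^u(\rho_u^1(x)).
\end{equation}
The first identity shows that $x$ satisfies all the row equations if and only if $\Phi(x) \in W_0 \otimes V \otimes \F^m$.

Exchanging the roles of the first two factors, we define $\Psi=\sum_j e_j\Psi_j$ and $\Psi^u$ in the same way. Then $\Psi(x) \in V \otimes W \otimes \F^m$ and $\rho_u^2(\Psi(x))=\Psi^u(\rho_u^2(x))$. The column equations hold if and only if $\Psi(x) \in V \otimes W_0 \otimes \F^m$.

Write elements of $T$, $T^1$, and $T^2$ as triples according to (\ref{eq:T}), and set
\begin{align*}
S &= \{(x,y,z) \in T : y=\Phi(x),\ z=\Psi(x)\}, \\
M_u^1 &= \{(x',y',z') \in T^1 : y'=\Phi^u(x')\}, \\
M_u^2 &= \{(x',y',z') \in T^2 : z'=\Psi^u(x')\}.
\end{align*}
By the definition of $T$, the triple $(x,\Phi(x),\Psi(x))$ belongs to $T$ exactly when $x$ solves (\ref{eq:grid}). This proves the first item.

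For the second item, let $\tuple t=(x,y,z) \in T$. By (\ref{eq:commute}), we have $\rho_u^1(\tuple t) \in M_u^1$ if and only if $\rho_u$ annihilates every entry of the matrix $y-\Phi(x) \in W^{D \times m}$. If $\tuple t \in S$, this happens for all $u$. If it happens for at least $l$ values of $u$, then $y=\Phi(x)$ by the third item of Lemma~\ref{lem:code}. The same reasoning applies to direction $2$ and $z-\Psi(x)$. Thus members of $S$ satisfy $M$ strongly, and weak satisfaction implies membership in $S$.

Finally, a view is a vector of $O(n)$ field elements. Membership in $M_u^a$ is tested by evaluating $O(n)$ explicit cubic polynomials over the fixed ring $J$, and agreement is a linear condition. This gives the last item.
\end{proof}

\section{Hardness} \label{sec:hard}

We derive the lower bounds from Theorem~\ref{thm:views} and Proposition~\ref{prop:main}, first for promise homomorphism problems and then for binary CSPs.

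\subsection{Promise homomorphism problems}

The second item of Theorem~\ref{thm:views} asks for two completely joined sets of views with $l$ distinct labels each. The following parameter measures whether the weak structure forces such a configuration.

\begin{definition}
Let $\rel A \to \rel B$. The \emph{spread} of $\AB$ is the largest $l$ such that, for every homomorphism $h \colon \rel A \to \rel B$, there is a multi-homomorphism $\mu$ from $\rel E$ to $\rel A^\circ$ with $|h(\mu(1))| \geq l$ and $|h(\mu(2))| \geq l$.
\end{definition}

\begin{theorem} \label{thm:criterion}
Assume ETH. There is a constant $c>0$ such that the following holds. If $\rel A \to \rel B$ are structures of arity $r \geq 1$ and the spread of $\AB$ is at least $l$, where $l \geq r/c$, then $\PHom\AB$ cannot be solved in time $O(\|\rel X\|^{cl/r})$. This remains true for inputs $\rel X$ that are given together with a homomorphism to $\rel B$.
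\end{theorem}

\begin{proof}
Set $c=\delta/(4\kappa)$ and assume $B=[k]$. The assumption on the spread gives $k \geq l$. Let $\theta$ be a sparse formula with $n$ variables. We may suppose that $n$ is large, so Proposition~\ref{prop:main} provides $S$ and $M$.

The universe of $\rel X$ consists of the triples $(u,\tuple r,\tuple c)$, where $u \in [k]$ and $\tuple r \in M_u^1$, $\tuple c \in M_u^2$ are agreeing views at $u$. Call $(u,\tuple r,\tuple c)$ and $(v,\tuple r',\tuple c')$ \emph{compatible} if $\tuple r$ agrees with $\tuple c'$ and $\tuple r'$ agrees with $\tuple c$. Notice that every element is compatible with itself. A tuple belongs to $R^{\rel X}$ if its entries are pairwise compatible and their labels form a tuple of $R^{\rel B}$. Sending each element to its label is then a homomorphism $\rel X \to \rel B$.

If $\theta$ is satisfiable, then $S \neq \emptyset$. The views from the first item of Theorem~\ref{thm:views} give a homomorphism $u \mapsto (u,\tuple r_u,\tuple c_u)$ from $\rel B$ to $\rel X$.

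Suppose next that $g \colon \rel A \to \rel X$ is a homomorphism, and let $h(a)$ be the label of $g(a)$. Then $h$ is a homomorphism from $\rel A$ to $\rel B$. Take $\mu$ from the definition of spread, and put $U=h(\mu(1))$ and $U'=h(\mu(2))$. For each $u \in U$, select $a \in \mu(1)$ with $h(a)=u$ and let $\tuple r_u$ be the view in direction $1$ stored in $g(a)$. For each $v \in U'$, select $a' \in \mu(2)$ with $h(a')=v$ and let $\tuple c_v$ be the view in direction $2$ stored in $g(a')$. The elements $a$ and $a'$ are equal or occur in a common tuple, so $g(a)$ and $g(a')$ are compatible. Hence every $\tuple r_u$ agrees with every $\tuple c_v$. The second item of Theorem~\ref{thm:views} shows that $S \neq \emptyset$, so $\theta$ is satisfiable.

It remains to bound the running time. We have $|X| \leq k\,2^{2\kappa n/l}$. As $\rel B$ is fixed, $\rel X$ has size $O(2^{2\kappa rn/l})$ and can be constructed in time $2^{2\kappa rn/l}\poly(n)$. Since $cl/r \geq 1$, an algorithm as in the statement would decide the satisfiability of $\theta$ in total time
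\[
\bigl(2^{2\kappa rn/l}\bigr)^{cl/r}\poly(n)=2^{\delta n/2}\poly(n),
\]
contrary to ETH.
\end{proof}

For complete graphs, the criterion determines the exponent up to a constant factor.

\begin{corollary} \label{cor:clique}
Assume ETH. There is a constant $c>0$ such that, for all $k \geq l \geq 1/c$, no algorithm running in time $O(N^{cl})$ distinguishes $N$-vertex graphs with a $k$-clique from those with no $l$-clique. This holds even for $k$-partite graphs.
\end{corollary}

\begin{proof}
Every homomorphism $\rel K_l \to \rel K_k$ is injective, so the choice $\mu(1)=\mu(2)=K_l$ shows that $(\rel K_l,\rel K_k)$ has spread $l$. The structure $\rel X$ in the proof of Theorem~\ref{thm:criterion} is now a $k$-partite graph with $N \leq \|\rel X\|$ vertices. Apply the theorem with $r=2$ and halve its constant.
\end{proof}

Because $k$ is unrestricted, we obtain total FPT-inapproximability in both its decision form and its optimization form.

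\begin{corollary} \label{cor:total}
Assume ETH.
\begin{enumerate}
\item Let $\Gamma$ be a class of pairs $(\rel K_l,\rel K_k)$ with $l \leq k$. If the values of $l$ in $\Gamma$ are bounded, then $\PHom(\Gamma)$ is solvable in polynomial time. Otherwise, it is not fixed-parameter tractable.
\item Let $\ell,F \colon \mathbb N \to \mathbb N$ be any functions with $\ell$ unbounded. No algorithm finds a clique of size at least $\ell(\omega(\rel X))$ in every $N$-vertex graph $\rel X$ in time $F(\omega(\rel X))\,N^{O(1)}$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $l$ is bounded, we search for an $l$-clique exhaustively. Suppose that $l$ is unbounded and that there is a fixed-parameter algorithm. It solves each individual problem $\PHom(\rel K_l,\rel K_k)$ from $\Gamma$ in time $O(N^e)$ with one and the same $e \geq 1$. A pair with $cl \geq e$ contradicts Corollary~\ref{cor:clique}.

For the second item, suppose that such an algorithm exists, with exponent $e \geq 1$. Fix $k$ for which $l=\ell(k)$ satisfies $cl \geq e$. Correctness on $\rel K_k$ implies $l \leq k$. On $k$-partite graphs we have $\omega(\rel X) \leq k$, so the algorithm runs in time $O(N^e)$. If the graph has a $k$-clique, then $\omega(\rel X)=k$ and the output has at least $l$ vertices. If it has no $l$-clique, the output is smaller. This again contradicts Corollary~\ref{cor:clique}.
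\end{proof}

\subsection{Binary constraint satisfaction}

A \emph{binary CSP} with $k$ variables and domain $\Sigma$ specifies a relation $C_{uv} \subseteq \Sigma^2$ for all $1 \leq u<v \leq k$. Its \emph{value} is the largest fraction of these $\binom k2$ constraints that is satisfied by an assignment $[k] \to \Sigma$. The pairs satisfied by an assignment form a graph on $[k]$. In our instances, this graph will be \emph{$l$-closed}: any two distinct vertices with at least $l$ common neighbours are adjacent. A dense graph of this kind must contain a large clique.

\begin{lemma} \label{lem:closed}
Let $k \geq l \geq 1$. An $l$-closed graph with $k$ vertices and at least $4k\sqrt{lk}$ edges contains a clique of size $2l$.
\end{lemma}

\begin{proof}
Repeatedly delete vertices of degree less than $4\sqrt{lk}$. This cannot remove all the edges, so we are left with an induced subgraph of minimum degree $\Delta \geq 4\sqrt{lk} \geq 4l$. It is still $l$-closed, and we work inside it.

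Let $u$ be a vertex of degree $\Delta$ and let $Y$ be its neighbourhood. A vertex outside $Y \cup \{u\}$ is not adjacent to $u$, so it has fewer than $l$ neighbours in $Y$. Hence fewer than $lk \leq \Delta^2/16$ edges join $Y$ to vertices outside $Y \cup \{u\}$. It follows that fewer than $\Delta/4$ vertices of $Y$ are incident with more than $\Delta/4$ of these edges.

There remain at least $3\Delta/4 \geq 2l$ vertices of $Y$, each with at least $3\Delta/4$ neighbours in $Y \cup \{u\}$. Any two of them have at least $3\Delta/2-(\Delta+1) \geq l$ common neighbours, so they form a clique.
\end{proof}

\begin{theorem} \label{thm:csp}
Assume ETH. There is a constant $c>0$ such that the following holds for all $0<\varepsilon \leq 1$ and $k \geq 2/(c\varepsilon^2)$. No algorithm running in time $O(N^{c\varepsilon^2k})$ distinguishes binary CSPs with $k$ variables and domain size $N$ that have value $1$ from those that have value less than $\varepsilon$.
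\end{theorem}

\begin{proof}
Set $c=\min\{1/128,\ \delta/(3072\kappa)\}$ and $l=\lfloor \varepsilon^2k/256 \rfloor$. Then $\varepsilon^2k \geq 256$, so $1 \leq l \leq k$ and $l \geq \varepsilon^2k/512$. Given a sparse formula $\theta$ with sufficiently many variables $n$, take $S$ and $M$ from Proposition~\ref{prop:main}.

The domain is $\Sigma=T^1 \times T^2 \times T^3$, and we regard a value of the variable $u$ as three views at $u$. The constraint $C_{uv}$ has two requirements. First, the two values lie in $M_u^1 \times M_u^2 \times T^3$ and $M_v^1 \times M_v^2 \times T^3$, respectively. Second, each view at $u$ agrees with each view at $v$ that has a different direction. If $\theta$ is satisfiable, then the value is $1$ by the first item of Theorem~\ref{thm:views}.

Conversely, suppose that an assignment satisfies at least an $\varepsilon$ fraction of the constraints, and let $\rel G$ be the graph of satisfied pairs. We claim that $\rel G$ is $l$-closed. Let distinct $u$ and $v$ have $l$ common neighbours. Neither is isolated, so the first requirement of $C_{uv}$ holds. For the second one, take a view at $u$ and a view at $v$ in different directions. Each common neighbour holds a view in the remaining direction that agrees with both of them, so the two views agree by Lemma~\ref{lem:third}. This proves the claim.

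The graph $\rel G$ has at least $\varepsilon\binom k2 \geq \varepsilon k^2/4 \geq 4k\sqrt{lk}$ edges. By Lemma~\ref{lem:closed}, it has a clique of size $2l$, which we split into sets $U$ and $U'$ of size $l$. The second item of Theorem~\ref{thm:views} now shows that $\theta$ is satisfiable.

Finally, $N \leq 2^{3\kappa n/l}$, and the instance can be constructed in time $N^2\poly(n)$. Since $c\varepsilon^2k \geq 2$, an algorithm as in the statement would decide the satisfiability of $\theta$ in total time
\[
N^{c\varepsilon^2k}\poly(n) \leq 2^{1536\kappa cn}\poly(n) \leq 2^{\delta n/2}\poly(n),
\]
contrary to ETH.
\end{proof}

\subsection{Summary and examples}

The three rows of Figure~\ref{fig:results} are Corollary~\ref{cor:clique}, Theorem~\ref{thm:criterion}, and Theorem~\ref{thm:csp}. Exhaustive search matches the first row, and it matches the last row for every constant $\varepsilon$, up to constant factors in the exponent. By complementing the input graph, Corollaries~\ref{cor:clique} and~\ref{cor:total} also apply to independent sets, with the exception of the remark on $k$-partite graphs.

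Large spread does not require a large clique in the weak structure. Let $\rel A$ consist of two triangle-free graphs of chromatic number $l$, with all edges added between them, and let $\rel B$ be any graph with $\rel A \to \rel B$. Every homomorphism to $\rel B$ takes at least $l$ values on each of the two parts, so the spread is at least $l$. Thus $\PHom\AB$ requires time $N^{\Omega(l)}$ under ETH even when $\rel B$ is an enormous clique, although $\rel A$ has no clique of size five.

On the other hand, large spread is not necessary for hardness. Grids in which each vertex has its own unary relation give a $\Wone$-hard class of non-promise problems~\cite{Gro07}, and their spread is bounded because their degree is.

\section{Conclusion}

We proved that ETH alone makes the clique problem totally FPT-inapproximable, and we determined the exponent of the promise clique problem, and of constant-factor approximation of binary CSPs, up to a constant factor.

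The main remaining question is whether total FPT-inapproximability follows from $\FPT \neq \Wone$. Our promise definition tests polynomials of constant degree, whereas a reduction from the exact clique problem would have to test arbitrary tables. It would also be interesting to know whether ETH makes $\PHom(\Gamma)$ intractable for every class of pairs $(\rel A,\rel K_k)$ in which the graphs $\rel A$ have unbounded chromatic number. Theorem~\ref{thm:criterion} says nothing about this when the graphs $\rel A$ have large girth.

\begin{thebibliography}{99}

\bibitem{ABB22} K.~Asimi, L.~Barto, and S.~Butti. Fixed-template promise model checking problems. In \emph{CP}, 2022.

\bibitem{ABD24} K.~Asimi, L.~Barto, and V.~Dalmau. The complexity of promise constraint satisfaction problem seen from the other side. arXiv:2402.06821, 2024.

\bibitem{BKM25} M.~Bafna, Karthik C.~S., and D.~Minzer. Near optimal constant inapproximability under ETH for fundamental problems in parameterized complexity. In \emph{STOC}, 2025.

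\bibitem{BKKMS16} E.~Ben-Sasson, Y.~Kaplan, S.~Kopparty, O.~Meir, and H.~Stichtenoth. Constant rate PCPs for Circuit-SAT with sublinear query complexity. \emph{J. ACM}, 63(4), 2016.

\bibitem{BS08} E.~Ben-Sasson and M.~Sudan. Short PCPs with polylog query complexity. \emph{SIAM J. Comput.}, 38(2), 2008.

\bibitem{CCK20} P.~Chalermsook, M.~Cygan, G.~Kortsarz, B.~Laekhanukit, P.~Manurangsi, D.~Nanongkai, and L.~Trevisan. From Gap-Exponential Time Hypothesis to fixed parameter tractable inapproximability: Clique, dominating set, and more. \emph{SIAM J. Comput.}, 49(4), 2020.

\bibitem{CHKX06} J.~Chen, X.~Huang, I.~A. Kanj, and G.~Xia. Strong computational lower bounds via parameterized complexity. \emph{J. Comput. Syst. Sci.}, 72(8), 2006.

\bibitem{CFLL25} Y.~Chen, Y.~Feng, B.~Laekhanukit, and Y.~Liu. Simple combinatorial construction of the $k^{o(1)}$-lower bound for approximating the parameterized $k$-clique. In \emph{SOSA}, 2025.

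\bibitem{CC88} D.~V. Chudnovsky and G.~V. Chudnovsky. Algebraic complexities and algebraic curves over finite fields. \emph{J. Complexity}, 4(4), 1988.

\bibitem{DF95} R.~G. Downey and M.~R. Fellows. Fixed-parameter tractability and completeness II: On completeness for W[1]. \emph{Theor. Comput. Sci.}, 141, 1995.

\bibitem{FGLSS96} U.~Feige, S.~Goldwasser, L.~Lov\'asz, S.~Safra, and M.~Szegedy. Interactive proofs and the hardness of approximating cliques. \emph{J. ACM}, 43(2), 1996.

\bibitem{FKLM20} A.~E. Feldmann, Karthik C.~S., E.~Lee, and P.~Manurangsi. A survey on approximation in parameterized complexity: Hardness and algorithms. \emph{Algorithms}, 13(6), 2020.

\bibitem{GS95} A.~Garcia and H.~Stichtenoth. A tower of Artin--Schreier extensions of function fields attaining the Drinfeld--Vladut bound. \emph{Invent. Math.}, 121, 1995.

\bibitem{Gro07} M.~Grohe. The complexity of homomorphism and constraint satisfaction problems seen from the other side. \emph{J. ACM}, 54(1), 2007.

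\bibitem{GLRSW24} V.~Guruswami, B.~Lin, X.~Ren, Y.~Sun, and K.~Wu. Parameterized inapproximability hypothesis under Exponential Time Hypothesis. In \emph{STOC}, 2024.

\bibitem{GLRSW25} V.~Guruswami, B.~Lin, X.~Ren, Y.~Sun, and K.~Wu. Almost optimal time lower bound for approximating parameterized CSP assuming ETH. In \emph{STOC}, 2025.

\bibitem{IP01} R.~Impagliazzo and R.~Paturi. On the complexity of $k$-SAT. \emph{J. Comput. Syst. Sci.}, 62(2), 2001.

\bibitem{IPZ01} R.~Impagliazzo, R.~Paturi, and F.~Zane. Which problems have strongly exponential complexity? \emph{J. Comput. Syst. Sci.}, 63(4), 2001.

\bibitem{KK22} Karthik C.~S. and S.~Khot. Almost polynomial factor inapproximability for parameterized $k$-clique. In \emph{CCC}, 2022.

\bibitem{KLM19} Karthik C.~S., B.~Laekhanukit, and P.~Manurangsi. On the parameterized complexity of approximating dominating set. \emph{J. ACM}, 66(5), 2019.

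\bibitem{Lin21} B.~Lin. Constant approximating $k$-clique is W[1]-hard. In \emph{STOC}, 2021.

\bibitem{LRSW23} B.~Lin, X.~Ren, Y.~Sun, and X.~Wang. Improved hardness of approximating $k$-clique under ETH. In \emph{FOCS}, 2023.

\bibitem{LRSZ20} D.~Lokshtanov, M.~S. Ramanujan, S.~Saurabh, and M.~Zehavi. Parameterized complexity and approximability of directed odd cycle transversal. In \emph{SODA}, 2020.

\bibitem{Marx08} D.~Marx. Parameterized complexity and approximation algorithms. \emph{Comput. J.}, 51(1), 2008.

\bibitem{Meir13} O.~Meir. IP = PSPACE using error-correcting codes. \emph{SIAM J. Comput.}, 42(1), 2013.

\bibitem{PS94} A.~Polishchuk and D.~A. Spielman. Nearly-linear size holographic proofs. In \emph{STOC}, 1994.

\bibitem{RS97} R.~Raz and S.~Safra. A sub-constant error-probability low-degree test, and a sub-constant error-probability PCP characterization of NP. In \emph{STOC}, 1997.

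\bibitem{RT97} M.~Yu. Rosenbloom and M.~A. Tsfasman. Codes for the $m$-metric. \emph{Probl. Inf. Transm.}, 33(1), 1997.

\bibitem{Rub18} A.~Rubinstein. Hardness of approximate nearest neighbor search. In \emph{STOC}, 2018.

\bibitem{Sti09} H.~Stichtenoth. \emph{Algebraic Function Fields and Codes}. Springer, second edition, 2009.

\bibitem{Tov84} C.~A. Tovey. A simplified NP-complete satisfiability problem. \emph{Discrete Appl. Math.}, 8(1), 1984.

\end{thebibliography}

\end{document}
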